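\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\Wa}{W_{\rm a}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\allowdisplaybreaks \numberwithin{equation}{section}

\begin{document}

\title[Blowup for the fractional Boussinesq equations]{Finite-time blowup of the unforced 2D fractional Boussinesq equations with dissipation of small order}
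\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-dimensional incompressible Boussinesq equations with fractional dissipation $(-\Delta)^{\frac\alpha2}u$ and $(-\Delta)^{\frac\beta2}\theta$ are not globally regular when $\alpha$ and $\beta$ are positive and smaller than an absolute constant. The singularity forms in the whole plane, from Schwartz initial data, with no external force. The same proof gives finite-time blowup for the unforced three-dimensional Navier-Stokes equations with dissipation of small positive order. The solution is a limit of exact analytic solutions. Each of them amplifies the next oscillation by the exponential of a power of its frequency, which exceeds the loss due to dissipation.
\end{abstract}
\maketitle

\section{Introduction}

We consider the Cauchy problem for the two-dimensional (2D) fractional Boussinesq equations
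\begin{equation}\label{Bouss}
\left\{\aligned
&\partial_tu+(u\cdot\nabla)u+\nu\Lambda^\alpha u+\nabla p=\theta e_2,\qquad x\in\R^2,\ t>0,\\
&\partial_t\theta+(u\cdot\nabla)\theta+\kappa\Lambda^\beta\theta=0,\\
&\nabla\cdot u=0,\\
&u(0,x)=u_0(x),\quad\theta(0,x)=\theta_0(x).
\endaligned\right.
\end{equation}
Here $u$ is the velocity, $p$ the pressure, $\theta$ the temperature, $e_2=(0,1)$ and $\Lambda=(-\Delta)^{\frac12}$. We write $\omega$ for the vorticity. The case of main interest is $\nu=\kappa=1$.

\vskip .1in
The central problem for \eqref{Bouss} is to decide which orders of dissipation prevent singularities. Chae \cite{Chae} and Hou and Li \cite{HL} showed that one full Laplacian is enough. Hmidi, Keraani and Rousset \cite{HKR1,HKR2} showed that a single dissipative term of order one is enough. Since the work of Jiu, Miao, Wu and Zhang \cite{JMWZ}, the line $\alpha+\beta=1$ has been regarded as critical. On this line, Li, Wu, Xu and Ye \cite{LWXY} recently obtained global regularity for $\alpha>\frac{\sqrt{57}-5}{4}$. Above it, Constantin and Vicol \cite{CV} treated $\beta>\frac2{2+\alpha}$. Stefanov, Wu, Xu and Ye treated $\alpha>\frac23$ in \cite{SWXY1}, and in \cite{SWXY2} a range with $\alpha\le\frac23$ which contains $\beta\ge\frac{4-2\alpha}{4+\alpha}$.

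\vskip .1in
All of these conditions are sufficient ones. To our knowledge, it has not been shown that any restriction on positive $\alpha$ and $\beta$ is needed at all.

\vskip .1in
For the inviscid Boussinesq equations, singularities have been constructed near corners and walls \cite{EJ,CH}, and from data of limited smoothness \cite{EP}. The cascade of layers introduced by C\'ordoba and Mart\'inez-Zoroa \cite{CM} gives blowup with an external force. This was done with a H\"older force by C\'ordoba, La\'in-Sanclemente and Mart\'inez-Zoroa \cite{CLM}, and with a smooth force by Alp\"oge and Buckmaster \cite{AB1}. For the 3D Euler equations the force was removed by OpenAI \cite{O1}; see also \cite{ABC,Z1}, and \cite{Z2} for the porous media equation. In the absence of a force, every oscillation of the cascade has to be placed in the initial data. Dissipation then damps an oscillation of frequency $N$ by a factor like $e^{-N^\alpha}$ before it is used.

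\vskip .1in
Our main result shows that blowup nevertheless occurs.

\begin{thm}\label{T1}
There is an absolute constant $\alpha_0>0$ with the following property. Let $\alpha,\beta\in(0,\alpha_0]$ and $\nu,\kappa\in[0,1]$. Then there are Schwartz data $(u_0,\theta_0)$ with $\nabla\cdot u_0=0$ and a time $T_*\in(0,1)$ such that the solution of \eqref{Bouss} satisfies
$$(u,\theta)\in C([0,T_*);H^m(\R^2))\quad\mbox{for all }m,\qquad \sup_{t<T_*}\|(u,\theta)(t)\|_{C^{9/10}}<\infty,$$
while, along a sequence $t_j\uparrow T_*$,
$$|\omega(t_j,0)|\to\infty\qquad\mbox{and}\qquad|\nabla\theta(t_j,0)|\to\infty.$$
\end{thm}

The argument applies equally to the 3D hypodissipative Navier-Stokes equations
\begin{equation}\label{NS}
\partial_tu+(u\cdot\nabla)u+\nu\Lambda^\alpha u+\nabla p=0,\qquad\nabla\cdot u=0,\qquad x\in\R^3.
\end{equation}

\begin{thm}\label{T2}
Let $\alpha\in(0,\alpha_0]$ and $\nu\in[0,1]$. There are a divergence-free Schwartz field $u_0$ and $T_*\in(0,1)$ such that the solution of \eqref{NS} belongs to $C([0,T_*);H^m(\R^3))$ for all $m$, stays bounded in $C^{9/10}$, and satisfies $|\omega(t_j,0)|\to\infty$ along a sequence $t_j\uparrow T_*$.
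\end{thm}

\begin{rem}
The constant $\alpha_0$ is effective but very small, and we do not compute it. We prove nothing near the line $\alpha+\beta=1$. The data depend on the parameters, and no stability of the blowup is asserted. The choices $\kappa=0$ and $\nu=0$ show that the order one in \cite{HKR1,HKR2} cannot be replaced by an arbitrary positive order. The fully inviscid cases are covered too, but we claim no priority for them.
\end{rem}

\begin{rem}
C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} proved blowup for \eqref{NS} with $\alpha<\frac{22-8\sqrt7}9$ and a force in $L^1_tC^{1,\epsilon}_x\cap L^\infty_tL^2_x$. Theorem \ref{T2} removes the force for small $\alpha$. An unreleased hypodissipative result is mentioned in \cite{Bu}. For $\alpha=2$, blowup with a smooth force is proved in \cite{O2}, and an unforced construction has been announced \cite{AB2}. We know the latter only through reports, according to which it rests on a discretely self-similar profile. None of these results is used here.
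\end{rem}

The overall plan comes from earlier work. As in \cite{CM,CMZ}, each layer amplifies a much finer one. As in \cite{O1}, we add localized waves to exact solutions so that the increments of the initial data are summable. The use of a moment at which the vorticity of a layer returns to zero is taken from the pendula of \cite{CLM}. The amplitudes obey the classical short-wave equations \cite{CC,FV,LH}. Two further ingredients allow us to include dissipation.

\vskip .1in
The first is a self-reproducing mechanism with very strong amplification. Consider a layer whose vorticity vanishes shortly before its temperature gradient passes through the vertical. Suppose the delay is $Q^{-1}$ and the gradient has size about $Q^4$. Then a suitable finer wave gains a factor $\exp(Q^{1/3})$. By tuning the amplitude of the layer, we make the new wave end in the same configuration, with delay $Q^{-B}$ for a fixed large $B$. All frequencies are fixed powers of $Q$, so the gain dominates the damping when $\alpha$ and $\beta$ are small.

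\vskip .1in
The second ingredient controls the mean flow generated by the new wave. The general energy estimate allows perturbations of the preceding shear layer to grow by far more than $\exp(Q^{1/3})$. We therefore elongate the envelope of the wave along that layer. For perturbations which vary slowly in the tangential directions, we find a norm in which the interaction with the layer is small; see \eqref{key}.

\section{The proof of Theorems \ref{T1} and \ref{T2}}

We prove both theorems together. In dimension $d=2$ let $S=(u,\theta)$. In dimension $d=3$ let $S=u$, delete all terms containing the temperature, and put $\beta=\alpha$, $\kappa=\nu$. If $z$ has the same components as $S$, then $z^u$ is its velocity part. Both systems take the form
\begin{equation}\label{sys}
\partial_tS+\PP(u\cdot\nabla S-\cB S)+\cD S=0,\qquad \cB S=(\theta e_2,0),\quad\cD S=(\nu\Lambda^\alpha u,\kappa\Lambda^\beta\theta),
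\end{equation}
where $\PP$ is the Leray projection on the velocity and the identity on the temperature. A \emph{solution} will always be real, odd in $x$, divergence free, and in $C([0,T];H^m)$ for all $m$, with $T\le1$. Bounds are uniform in $t\in[0,T]$ unless stated otherwise. Our convention is $(\nabla u)_{ij}=\partial_ju_i$.

The letter $C$ denotes absolute constants. We fix a small absolute constant $\varepsilon$, and then a large absolute constant $B$. \emph{No constant $C$ depends on $\varepsilon$ or $B$.} We set
$$\alpha_0=\frac1{20B^4}.$$
The proof has two parts. In Part 1 we add a prescribed wave to an exact solution. In Part 2 we choose the waves and iterate.

\subsection{Part 1: adding a wave to an exact solution}

Let $x=X(t,y)$ be the flow of a solution $S$, where $X(0,\cdot)$ may be any rotation, and let $F=\nabla_yX$. We regard functions of $x$ as functions of $y$, without changing their components. The symbols $\nabla$, $\dv$, $\Delta$, $\PP$ and $\cD$ always refer to $x$. With $z^\sharp=F^{-1}z^u$, we have
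$$z^u\cdot\nabla=z^\sharp\cdot\nabla_y,\qquad\dv z^u=\dv_yz^\sharp.$$
We use the strips
$$\Sigma(r,r')=\{y\in\mathbb C^d:\ |\im y_i|<r\ \ (i<d),\ \ |\im y_d|<r'\}.$$
Bounded holomorphic extensions of our functions are continuous in time on smaller strips, by the three-lines theorem.

\begin{defn}
A solution $S$ is \emph{$L$-regular} if $\|S\|_{H^5}\le L$, and $F$, $F^{-1}$, $\nabla S$ extend holomorphically in $y$ to $\Sigma(L^{-1},L^{-1})$ with bound $L$.

A solution $S$ is an \emph{$M$-layer over $S^\circ$} if $S^\circ$ is an $M^\varepsilon$-regular solution, $\|S\|_{H^5}\le M^5$, and, in suitably rotated Lagrangian coordinates of $S^\circ$, the difference $W=S-S^\circ$ extends holomorphically to $\Sigma(M^{-\varepsilon},M^{-1-\varepsilon})$ with
\begin{equation}\label{layer}
|W|\le M^{-1+\varepsilon},\qquad|W^\sharp_d|\le M^{-\frac32+\varepsilon}.
\end{equation}
\end{defn}

\begin{lemma}\label{Lflow}
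Let $S$ be an $M$-layer over $S^\circ$, with $M$ large, and let $Y(t,\cdot)$ be the flow of $W^\sharp$. On $\frac12\Sigma(M^{-\varepsilon},M^{-1-\varepsilon})$, the maps $Y^{\pm1}$ are holomorphic, and their Jacobian matrices and $\nabla S$ are bounded by $M^{C\varepsilon}$. Moreover, $S$ is $M^5$-regular.
\end{lemma}

\begin{proof}
By \eqref{layer}, forward and backward trajectories which start in one half of the strip stay in three quarters of it. There Cauchy's estimate gives $|\nabla W|\le M^{C\varepsilon}$. In the variables $(y_1,\dots,y_{d-1},My_d)$, the Jacobian matrix of the vector field $W^\sharp$ is $O(M^{-\frac12+C\varepsilon})$, and its first $d-1$ rows are $O(M^{-1+C\varepsilon})$. By Gronwall's inequality, the same bounds hold for the Jacobian matrices of $Y^{\pm1}-{\rm id}$. Returning to $y$ gives the first assertion. The second follows because the flow of $S$ is $X^\circ\circ Y$.
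\end{proof}

Let $D_t=\partial_t+u\cdot\nabla$ and
$$\cL_Sz=(I-2\PP)(z^u\cdot\nabla S)+\PP\cB z.$$
For divergence-free $z$ we have $\dv(u\cdot\nabla z^u)=\dv(z^u\cdot\nabla u)$. Hence $S+z$ solves \eqref{sys} if and only if
\begin{equation}\label{pert}
D_tz=\cL_Sz-\cD z-\PP(z^u\cdot\nabla z).
\end{equation}
Also, any equation of the form $D_tz=\cL_Sz+\PP f$ implies $D_t\dv z^u=0$. This will keep all our iterates divergence free.

Given lengths $\ell=(\ell_1,\dots,\ell_d)$ in $(0,1)$ and $\rho\ge1$, put $\Sigma_\rho=\{|\im y_i|<\rho\ell_i\ \mbox{for all }i\}$. For $f$ holomorphic on $\Sigma_\rho$, let
$$\|f\|_\rho=\sum_{|\gamma|\le2}\ \sup_{|h_i|<\rho\ell_i}\|(\ell\partial_y)^\gamma f(\cdot+ih)\|_{L^2(\R^d)},\qquad\ell\partial_y=(\ell_1\partial_{y_1},\dots,\ell_d\partial_{y_d}).$$
Cauchy's estimate and the Sobolev inequality give, for $\rho'<\rho\le4$,
$$\|\ell\partial_yf\|_{\rho'}\le\frac{C\|f\|_\rho}{\rho-\rho'},\qquad\sup_{\Sigma_\rho}|f|\le\frac{C\|f\|_\rho}{\min\ell_i^2},\qquad\|f_1f_2\|_\rho\le\frac{C\|f_1\|_\rho\|f_2\|_\rho}{\min\ell_i^2}.$$
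Multiplication by a function holomorphic on $\Sigma_5$ has norm at most $C$ times its supremum. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{Lop}
Let $S$ be $L$-regular with $L\ge2$, and use its Lagrangian coordinates. Let $K\ge1$, $\rho\in[1,4]$ and $\ell_i\le L^{-C_1}$, where $C_1$ is a large absolute constant. Then $\cD=\cD'+\cD''$, and
\begin{gather*}
\|\PP z\|_\rho\le C\|z\|_\rho,\qquad\|\cL_Sz\|_\rho\le C(1+\|\nabla S\|_{L^\infty})\|z\|_\rho,\\
\|\cD'z\|_\rho\le CK^{\alpha_0}\|z\|_\rho,\qquad\|\cD''z\|_\rho\le L^CK^{\alpha_0-1}\|\nabla_yz\|_\rho.
\end{gather*}
The commutators of $\PP$, $\cL_S$ and $\cD'$ with a real translation $y\mapsto y+h$ have norm at most $L^CK^{\alpha_0}|h|$.
\end{lemma}

Since $S$ is odd, the origin is a particle trajectory. Put $A(t)=\nabla u(t,0)$. A short wave at the origin has a wave vector $\xi$ and an amplitude $V=(v,a)$, or $V=v$ if $d=3$, with $v\cdot\xi=0$. They obey
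\begin{equation}\label{xi}
\xi'=-A^T\xi,
\end{equation}
\begin{equation}\label{amp}
v'=-Av+2\frac{\xi\cdot Av}{|\xi|^2}\xi+a\,\pi_\xi e_2-\delta_1v,\qquad a'=-v\cdot\nabla\theta(t,0)-\delta_2a.
\end{equation}
Here $\pi_\xi$ is the orthogonal projection onto the complement of $\xi$. The \emph{dampings of frequency $N$} are $\delta_1=\nu|N\xi|^\alpha$ and $\delta_2=\kappa|N\xi|^\beta$.

Let $t_0\in[0,T]$. We call a continuous function $w>0$ a \emph{$(J,\lambda)$-weight based at $t_0$} if, whenever $t'$ lies between $t_0$ and $t$,
\begin{equation}\label{weight}
w(t')\le Jw(t),\qquad|\mathcal U(t,t')|\le J\frac{w(t)}{w(t')}.
\end{equation}
Here $\mathcal U$ is the propagator of \eqref{amp}, and the bound is required for all continuous $\delta_1,\delta_2$ with values in $[0,\lambda]$. For $t<t_0$ it concerns the backward evolution.

\begin{prop}\label{P}
Let $M$ be large in terms of $\varepsilon$ and $B$, and let $N=M^B$. Let $\lambda\ge\log M$, and let $J$ be an integer with $\lambda^2\le J\le M^\varepsilon$. Let $S$ be an $M$-layer over $S^\circ$ on $[0,T]$, and let $\xi$ solve \eqref{xi}. Assume that
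$$\|\nabla S^\circ\|_{L^\infty}+N^{2\alpha_0}\le\lambda^{\frac12},\qquad\|\nabla S\|_{L^\infty}\le J^{\frac12},\qquad J^{-1}\le|\xi|\le J.$$
Let $w$ be a $(J,\lambda)$-weight based at $t_0$, and let $V$ solve \eqref{amp} with the dampings of frequency $N$. Assume that
\begin{equation}\label{wsmall}
|V|\le w\le Je^{\lambda(t-T)},\qquad|V||\xi|\le J^{\frac12}.
\end{equation}
Then there is an $N$-layer $S^+$ over $S$ on $[0,T]$ such that
\begin{equation}\label{Pgrad}
\|\nabla(S^+-S)\|_{L^\infty}\le|V||\xi|+1,\qquad|\nabla(S^+-S)(t,0)-V\otimes\xi|\le M^{-\frac1{10}},
\end{equation}
and, for every $m$,
\begin{equation}\label{PH}
\|(S^+-S)(t)\|_{H^m}\le C_mN^{2m}e^{\lambda(t-T)}.
\end{equation}
At $t=0$, \eqref{PH} also holds for $\langle x\rangle^m(S^+-S)$. If $V$ is multiplied by a real parameter, within the range allowed by \eqref{wsmall}, then $\nabla S^+(\cdot,0)\in C([0,T])$ depends continuously on that parameter.
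\end{prop}

\begin{proof}
As in Grenier's method \cite{Gr}, we first build an approximate solution whose error is small enough to survive all instabilities. We then correct it.

\vskip .1in
\noindent\textbf{Step 1: the two-scale equations.}
We use the Lagrangian coordinates of $S^\circ$, so that $D_t=\partial_t+W^\sharp\cdot\nabla_y$, and we take
$$\ell_i=M^{-\frac14}\quad(i<d),\qquad\ell_d=M^{-\frac54}.$$
The symbol $\eta$ stands for $M^{-\frac14+C\varepsilon}$, where $C$ changes a bounded number of times. We choose $\varepsilon$ so that $\eta\le M^{-\frac15}$ throughout.

Let $D_t\varphi=0$ and $\varphi(0,x)=\xi(0)\cdot x$. Then $\nabla\varphi(t,0)=\xi(t)$. By Lemma \ref{Lflow}, $\nabla\varphi$ and $\nabla S$ are bounded by $M^{C\varepsilon}$ on the strip of that lemma. With $y/\ell=(y_i/\ell_i)_i$, Cauchy's estimate and \eqref{layer} give
\begin{equation}\label{freeze}
|\nabla\varphi-\xi|+|\nabla S-\nabla S(t,0)|\le\eta|y/\ell|,\qquad|W^\sharp_i|\le\eta\ell_i\qquad\mbox{on }\Sigma_5.
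\end{equation}

A profile $\Phi(y,\psi)=\sum_n\Phi_n(y)e^{in\psi}$ represents the function obtained by setting $\psi=N\varphi$. Thus $\nabla=\nabla_0+N\nabla\varphi\,\partial_\psi$ on profiles, where $\nabla_0$ is the $x$-gradient at fixed $\psi$. We use the algebra norms
$$|\Phi|_\rho=\sum_ne^{\rho|n|}\sup_{\Sigma_\rho}e^{\rho|\re y/\ell|}|\Phi_n(y)|,\qquad1\le\rho\le4.$$
The operators $\ell\partial_y$ and $\partial_\psi$, and multiplication by $y/\ell$, cost $C/(\rho-\rho')$ when $\rho$ is lowered to $\rho'$. We only use gaps $\rho-\rho'\ge J^{-3}$, so this cost is at most $M^{C\varepsilon}$.

On the harmonic $n$, where $1\le|n|\le J$, define $\cK$ by
$$-\Delta=|nN\xi|^2(1+\cK).$$
Then $\cK$ is multiplication by $\nabla\varphi\cdot\nabla\varphi/|\xi|^2-1$, plus a differential operator in $\ell\partial_y$ of order two with coefficients $O(M^C/N)$. By \eqref{freeze}, it has norm at most $\eta$ with gap $J^{-3}$. Hence
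\begin{equation}\label{Kj}
|\cK^j\Phi|_{\rho-J^{-2}}\le\eta^j|\Phi|_\rho,\qquad1\le j\le J.
\end{equation}
Let $\cT_\gamma=\sum_{j<J}\binom\gamma j\cK^j$. We replace $\cD$ and $\PP$ by the differential operators
$$\cD_J=\big(\nu|nN\xi|^\alpha\cT_{\alpha/2},\ \kappa|nN\xi|^\beta\cT_{\beta/2}\big),\qquad\PP_J=|nN\xi|^{-2}(\nabla\dv-\Delta)\cT_{-1}.$$
On the temperature, $\PP_J$ and $\pi_\xi$ are understood as the identity. By \eqref{freeze} and \eqref{Kj},
\begin{equation}\label{princ}
\PP_J=\pi_\xi+O(\eta),\qquad\cD_J=(\nu|nN\xi|^\alpha,\kappa|nN\xi|^\beta)+O(\eta).
\end{equation}
The profile $U=\PP_J\Phi$ is exactly divergence free, and for some scalar $p_1$,
\begin{equation}\label{gauge}
\Phi^u=U^u+\nabla p_1+(-\cK)^J\Phi^u.
\end{equation}

We look for an approximate increment
$$\Wa=N^{-1}U+N^{-\frac32}z,\qquad U=\PP_J\Phi,$$
where $\Phi$ has harmonics $1\le|n|\le J$, and $z$ is divergence free and independent of $\psi$. The unknown $\Phi^u$ is an impulse variable in the sense of \cite{Os}. Incompressibility gives $U^u\cdot\nabla\varphi=-N^{-1}\partial_\psi^{-1}\dv_0U^u$. Therefore $\cN=N\Wa^u\cdot\nabla\Wa$ equals
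\begin{equation}\label{N}
\aligned
\cN={}&N^{-1}(U+N^{-\frac12}z)^u\cdot\nabla_0(U+N^{-\frac12}z)\\
&+\big(N^{-\frac12}z^u\cdot\nabla\varphi-N^{-1}\partial_\psi^{-1}\dv_0U^u\big)\partial_\psi U.
\endaligned
\end{equation}
Let $\cN_0$ be its mean in $\psi$, and let $\cN_{\rm osc}$ be its part with $1\le|n|\le J$. We shall solve approximately
\begin{equation}\label{osc}
D_t\Phi+\big((\nabla u)^T(\Phi^u-U^u),0\big)+U^u\cdot\nabla S-\cB U+\cD_JU+\cN_{\rm osc}=0,
\end{equation}
\begin{equation}\label{mean}
\partial_tz=(\cL_{S^\circ}-\PP\cD')z-\PP\big(W^u\cdot\nabla z+z^u\cdot\nabla W+\cD''z+N^{\frac12}\cN_0\big).
\end{equation}
Here $\cD'$ and $\cD''$ come from Lemma \ref{Lop}, applied to $S^\circ$ with $L=M^\varepsilon$ and $K=N^2$.

\vskip .1in
\noindent\textbf{Step 2: the linear estimates.}
By \eqref{freeze} and \eqref{princ}, the linear part of \eqref{osc} differs by an operator of norm $\eta$ from the system
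\begin{equation}\label{frozen}
\partial_t\Phi_n+\big(A^T(I-\pi_\xi)\Phi_n^u,0\big)+\pi_\xi\Phi_n^u\cdot\nabla S(t,0)-\cB\Phi_n+{\rm diag}(\delta_1,\delta_2)\pi_\xi\Phi_n=0.
\end{equation}
Its coefficients do not depend on $y$. Its dampings are those of frequency $|n|N$, and they are at most $N^{2\alpha_0}\le\lambda$. Write $\Phi_n=(v+q\xi,a)$ with $v\cdot\xi=0$. Then \eqref{frozen} is equivalent to \eqref{amp} together with
$$q'=(a\xi_2-2\xi\cdot Av)/|\xi|^2.$$
By both inequalities in \eqref{weight}, the propagator of \eqref{frozen} is at most $J^Cw(t)/w(t')$ for $t'$ between $t_0$ and $t$. Let $\Phi^{(0)}$ be the solution of \eqref{frozen} with $q(t_0)=0$ and
$$\pi_\xi\Phi^{(0)}=V(t)\chi(y)\sin\psi,\qquad\chi(y)=\exp\Big(-\sum_i(y_i/\ell_i)^2\Big).$$
Then $|\Phi^{(0)}|_4\le J^Cw$.

For the mean equation we introduce
$$\Pi z(y)=\int_0^1z(y+sM^{-\frac12}e_d)\,ds,\qquad\|z\|^*_\rho=\|z\|_\rho+M^{\frac14}\|\Pi z\|_\rho.$$
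The commutators of $\Pi$ with $\PP$, $\cL_{S^\circ}$, $\cD'$ and $(F^\circ)^{-1}$ are $O(M^{-\frac12+C\varepsilon})$. Thus, in the starred norm, $\PP$ is bounded by $C$ and $\cL_{S^\circ}-\PP\cD'$ is bounded by $C\lambda^{\frac12}\le\lambda$. The propagator of the latter is at most $e^{\lambda(t-t')}$ for $t'\le t$. The operator $\cD''$ has norm at most $M^CN^{-2}$.

We claim that, for divergence-free $z$ and $\rho-\rho'\ge J^{-3}$,
\begin{equation}\label{key}
\|W^u\cdot\nabla z+z^u\cdot\nabla W\|^*_{\rho'}\le\eta\|z\|^*_\rho.
\end{equation}
Consider first the unstarred norm. The term $W^\sharp\cdot\nabla_yz$ is controlled by \eqref{freeze}. For $i<d$ we have $|\partial_{y_i}W|\le M^{-1+C\varepsilon}$. There remains $z_d^\sharp\partial_{y_d}W$, where only $|\partial_{y_d}W|\le M^{C\varepsilon}$ is known. Since $\partial_{y_d}z_d^\sharp=-\sum_{i<d}\partial_{y_i}z_i^\sharp$,
$$\|z_d^\sharp\|_{\rho'}\le\|\Pi z_d^\sharp\|_{\rho'}+M^{-\frac12}\|\partial_{y_d}z_d^\sharp\|_{\rho'}\le M^{C\varepsilon}\big(\|\Pi z\|_\rho+M^{-\frac12}M^{\frac14}\|z\|_\rho\big)\le\eta\|z\|_\rho^*.$$
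For the second part of the norm, write the expression in \eqref{key} as
$$\sum_i\partial_{y_i}\big(W_i^\sharp z+z_i^\sharp W\big).$$
Each bracket has norm at most $M^{-1+C\varepsilon}\|z\|_\rho$. A tangential derivative costs $M^{\frac14+C\varepsilon}$, and $\Pi\partial_{y_d}$ has norm at most $2M^{\frac12}$. After multiplication by $M^{\frac14}$ the total is at most $\eta\|z\|_\rho$. This proves \eqref{key}.

\vskip .1in
\noindent\textbf{Step 3: the approximate solution.}
We measure pairs by
$$[\Phi,z]_\rho=\sup_t\big(w(t)^{-1}|\Phi(t)|_\rho+e^{\lambda(T-t)}\|z(t)\|_\rho^*\big).$$
Every term of $\cN_{\rm osc}$ contains a factor $U$ and has a prefactor at most $N^{-\frac12}$. The term $(z^u\cdot\nabla\varphi)\partial_\psi U$ has mean zero, so the terms of $N^{\frac12}\cN_0$ also have prefactors at most $N^{-\frac12}$. In view of \eqref{wsmall}, the nonlinear terms have Lipschitz constant $M^CN^{-\frac12}\le\eta$ on the ball $[\Phi,z]_\rho\le M$.

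Start from $(\Phi^{(0)},0)$ and perform $J$ Picard iterations of the Duhamel formulas of Step 2. We integrate \eqref{osc} from $t_0$ in both directions, with $\Phi(t_0)=\Phi^{(0)}(t_0)$. We integrate \eqref{mean} forward, with $z(0)=0$. Each iteration lowers $\rho$ by $J^{-1}$ and contracts differences by a fixed factor $\eta$. It also preserves reality and oddness in $(y,\psi)$. The last iterate satisfies
$$[\Phi-\Phi^{(0)},z]_3\le\eta,$$
and it solves \eqref{osc} and \eqref{mean} up to errors $M^C\eta^J$. In particular, for real $y$,
\begin{equation}\label{gradWa}
\nabla\Wa=V\otimes\xi\ \chi\cos(N\varphi)+O(\eta).
\end{equation}
The equations for the last iterate bound $\partial_t\Phi$ and $\partial_tz$ by $M^C$. The time derivatives of the coefficients of $\cK$ are also $O(M^C)$, since $D_t\nabla\varphi=-(\nabla u)^T\nabla\varphi$ and $\partial_tF^\circ=(\nabla u^\circ)F^\circ$.

We claim that the residual
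$$\cR=\PP\big(D_t\Wa+\Wa^u\cdot\nabla S+\Wa^u\cdot\nabla\Wa-\cB\Wa+\cD\Wa\big)$$
satisfies
\begin{equation}\label{res}
\|\cR\|_{L^2}\le M^Ce^{-J}.
\end{equation}
Besides the iteration error, there are three contributions.
\begin{itemize}
\item The harmonics $|n|>J$ of $\cN$ are $O(M^Ce^{-2J})$.
\item Insert \eqref{gauge} into \eqref{osc}. The term $(D_t+(\nabla u)^T)\nabla p_1=\nabla D_tp_1$ is annihilated by $\PP$. The term $(D_t+(\nabla u)^T)\cK^J\Phi^u$ is $O(M^C\eta^{J-1})$, by \eqref{Kj} and the Leibniz rule.
\item For $0<\gamma<1$ and every real $k\ge-1$,
$$\Big|(1+k)^\gamma-\sum_{j<J}\binom\gamma jk^j\Big|\le4|k|^J.$$
This follows from $\sum_j|\binom\gamma j|=2$, on treating $|k|\le1$ and $k>1$ separately. For fixed $n$ and $t$, the operator $\cK$ is a Fourier multiplier in $x$ with symbol at least $-1$. Plancherel's theorem and \eqref{Kj} give
$$\|(\cD-\cD_J)(U_ne^{inN\varphi})\|_{L^2}\le4\lambda\|\cK^J(U_ne^{inN\varphi})\|_{L^2}\le M^C\eta^J.$$
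\end{itemize}
This proves \eqref{res}.

\vskip .1in
\noindent\textbf{Step 4: the exact solution.}
From now on $y$ denotes the Lagrangian coordinates of $S$, rotated so that $\varphi=|\xi(0)|y_d$. By Lemma \ref{Lflow}, the change of coordinates maps $\Sigma(M^{-5},M^{-5}N^{-1})$ into the strip $\Sigma_1$ of the preceding steps, and $|\im N\varphi|\le1$ there. Consequently $\Wa$ and $D_t\Wa$ are bounded by $M^CN^{-1}$ on this strip, both pointwise and in $L^2$ on each translate of $\R^d$. For the $L^2$ bound we use the mean value inequality and the fact that the real change of coordinates preserves measure. The identity preceding \eqref{N} also gives
\begin{equation}\label{normal}
|(\Wa^\sharp)_d|=|\xi(0)|^{-1}|\Wa^u\cdot\nabla\varphi|\le M^CN^{-\frac32}.
\end{equation}

We now take $\ell_i=N^{-\varepsilon}$ for $i<d$, and $\ell_d=N^{-1-\varepsilon}$. Since $B\varepsilon$ is large, Lemma \ref{Lop} applies to $S$ with $L=M^5$ and $K=N^2$. By \eqref{gradWa} and Cauchy's estimate,
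$$\sup_{\Sigma_5}|\nabla\Wa|\le J^{\frac12}+\eta+M^CN^{-\varepsilon}\le2J^{\frac12}.$$
Writing $\cR=D_t\Wa-\cL_S\Wa+\cD\Wa+\PP(\Wa^u\cdot\nabla\Wa)$, we find $\|\cR\|_4\le N^C$. Recall that $J\ge(\log M)^2$. The three-lines theorem and \eqref{res} yield
$$\|\cR\|_2\le N^Ce^{-J/4}\le e^{-J/5}.$$

By \eqref{pert}, $S^+=S+\Wa+E$ is a solution if $E(0)=0$ and
$$\partial_tE=\big\{\cL_SE-\PP\cD'E-\PP(E^u\cdot\nabla\Wa)\big\}-\mathcal F(E)-\cR,$$
where
$$\mathcal F(E)=\PP\big(\cD''E+(\Wa+E)^\sharp\cdot\nabla_yE\big).$$
The operator in braces is bounded by $\Lambda_0=CJ^{\frac12}$ in each norm $\|\cdot\|_\rho$. We solve the Duhamel equation by the usual Cauchy-Kovalevskaya argument \cite{Ni}. Put $\Delta_{t,\rho}=2-\rho-\frac t2$ and
$$|||E|||=\sup e^{-\Lambda_0t}\big(\|E(t)\|_\rho+\Delta_{t,\rho}^{\frac12}\|\ell\partial_yE(t)\|_\rho\big),$$
where the supremum is over $t\le T$ and $\rho\ge1$ with $\Delta_{t,\rho}>0$. On the ball $|||E|||\le e^{-J/6}$, Lemma \ref{Lop} and \eqref{normal} give
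$$\|\mathcal F(E_1)-\mathcal F(E_2)\|_\rho\le N^{-\frac14}e^{\Lambda_0t}\Delta_{t,\rho}^{-\frac12}|||E_1-E_2|||.$$
Apply Cauchy's estimate from the radius $\rho+\frac12\Delta_{t,\rho}$. The same bound then holds for $\ell\partial_y$ of the difference, with $C\Delta_{t,\rho}^{-3/2}$ in place of $\Delta_{t,\rho}^{-1/2}$. Since
$$\int_0^t\Delta_{t',\rho}^{-\frac12}\,dt'\le C,\qquad\int_0^t\Delta_{t',\rho}^{-\frac32}\,dt'\le C\Delta_{t,\rho}^{-\frac12},$$
the Duhamel map has Lipschitz constant $CN^{-\frac14}$. It sends $0$ to an element of norm at most $Ce^{-J/5}$. It therefore has a fixed point in the ball. This fixed point is real, odd and divergence free, and $\|E(t)\|_1\le e^{-J/7}$.

Now \eqref{Pgrad} follows from \eqref{gradWa}. The bounds on $\Wa$ and $E$ give \eqref{layer} with $N$ in place of $M$. They also give $\|S^+\|_{H^5}\le M^CN^4\le N^5$, and $S$ is $N^\varepsilon$-regular by Lemma \ref{Lflow}. So $S^+$ is an $N$-layer over $S$.

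By Step 3 and \eqref{wsmall}, the bounds on $\Wa$ carry the factor $e^{\lambda(t-T)}$. Also $e^{-J/7}\le e^{-\lambda}$. Cauchy's estimate thus gives \eqref{PH}. At $t=0$ we have $z=E=0$, and the exponential weight in $|\cdot|_\rho$ gives the weighted bound. Finally, $\Wa$ is a polynomial in a scalar factor of $V$, and the contraction defining $E$ is uniform and continuous in this factor. This proves the last assertion.
\end{proof}

\subsection{Part 2: amplification and iteration}

We first put the amplitude equations in a form common to both dimensions. If $d=2$, regard $\R^2$ as a subspace of $\R^3$ and extend $A$ by zero. Let
$$Z'=AZ,\qquad Z(0)=e_3.$$
We only use wave vectors with $\xi\cdot Z=0$, a condition preserved by \eqref{xi}. We write $\xi^\perp=Z\times\xi$, and we set
$$\begin{array}{llll}
d=2:&\ G=\nabla\theta(t,0),&\ g=e_2,&\ v=b\,\xi^\perp/|\xi|^2;\\[1ex]
d=3:&\ G=(A^T-A)Z,&\ g=-2AZ/|Z|^4,&\ v=b\,\xi^\perp/|\xi|^2+aZ/|Z|^2.
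\end{array}$$
Then \eqref{amp} becomes
\begin{equation}\label{ab}
a'=-\frac{\xi^\perp\cdot G}{|\xi|^2}\,b-\delta_2a,\qquad b'=fa-\delta_1b,\qquad f=\xi^\perp\cdot g,
\end{equation}
with $\delta_2=\delta_1$ if $d=3$.

To check this for $d=3$, note that $a=v\cdot Z$, so $a'=-v\cdot G-\delta_1a$. In the orthonormal frame along $\xi,\xi^\perp,Z$, we have $v_2=b|Z|/|\xi|$ and $v_3=a/|Z|$. Moreover,
$$v_2'=-A_{22}v_2-2A_{23}v_3-\delta_1v_2,\qquad\Big(\log\frac{|Z|}{|\xi|}\Big)'=A_{33}+A_{11}=-A_{22}.$$
This gives the equation for $b$. For $d=2$ the term $-2A_{23}v_3$ is replaced by $a\,\xi^\perp\cdot e_2/|\xi|$.

We also need bounds on time derivatives. They are proved in Appendix \ref{app}.

\begin{lemma}\label{Ltime}
If $S$ is $L$-regular and $\gamma\ge2+\|\nabla S\|_{L^\infty}+L^{\alpha_0}+\log L$, then $|\partial_t^j\nabla S(t,0)|\le\gamma^C$ for $j=0,1,2$.
\end{lemma}

We can now state the induction hypothesis. Let $Q_0$ be large in terms of all previous constants.

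\begin{defn}
Let $Q\ge Q_0$, and put
$$M=Q^{B^3},\qquad N=M^B,\qquad\lambda=Q^{\frac14}.$$
A \emph{$Q$-configuration} consists of an $M$-layer $S$ over some $S^\circ$ on $[0,T]$, a time $t_0\in[0,T)$, a wave vector $\xi$, and a solution $(a,b)$ of \eqref{ab} with the dampings of frequency $N$, such that the following hold.
\begin{enumerate}
\item[(C1)] $\|\nabla S^\circ\|_{L^\infty}\le Q^{5/B}$, $\|\nabla S\|_{L^\infty}\le Q^5$, $|F(t,0)^{\pm1}|\le Q^5$, and $Q^{-2}\le T-t_0\le Q^{-\frac12}$. Here $F$ belongs to $S$.
\item[(C2)] System \eqref{ab} has a $(Q^{20},\lambda)$-weight $w$ based at $t_0$, with $|a|+|b|\le w\le Q^{20}$ on $[0,T]$ and $w\le e^{-\lambda}$ on $[0,t_0)$.
\item[(C3)] With $c=f'(T)$, we have
$$|\xi(T)|=a(T)=1,\quad f(T)=0,\quad Q^{-1}\le|c|\le Q,\quad b(T)=-\tfrac12cQ^{-2B}.$$
Moreover $cb(t_0)>0$, and $b$ has exactly one zero in $[t_0,T]$.
\item[(C4)] At time $T$, $\big||Z|-1\big|+\big||Z\times g|-1\big|\le2Q_0^{-\frac12}-Q^{-\frac12}$.
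\end{enumerate}
\end{defn}

\begin{lemma}\label{Lbase}
There is a $Q_0$-configuration with Schwartz initial data.
\end{lemma}

\begin{proof}
Take $\theta_0=0$ and $u_0=e^{-|x|^2}\Omega\times x$, where $\Omega=e_3$ if $d=2$ and $\Omega=(\frac12,0,1)$ if $d=3$. On a short time interval the solution exists and $\|e^{\Lambda/2}u\|_{H^5}$ is bounded. This is the classical energy estimate for $e^{(1-Ct)\Lambda}u$ (see, e.g., \cite{LO}), in which the dissipation has a favorable sign. After shortening the interval, $S$ is $L_0$-regular, with $L_0$ independent of $Q_0$. It is thus an $M$-layer over itself.

At $t=0$ we have $Z=e_3$ and $g=e_2$. For $\xi(0)=e_2$ we get $f(0)=0$, and we claim that $f'(0)\ne0$. If $d=2$, then $f=\xi_1$ and $f'(0)=-1$. If $d=3$, then
$$f=2\xi\cdot(Z\times Z')/|Z|^4,\qquad Z''=-(\nabla^2p+\nu\Lambda^\alpha\nabla u)(t,0)Z.$$
Since $\partial_3u_{0,1}$ is odd in $x_2$, this gives $f'(0)=-1-2\partial_1\partial_3p(0,0)$. Put $r=|x|$ and $\chi_0=e^{-2r^2}$. At $t=0$, $\Delta p$ is a radial function minus $r^{-1}\chi_0'(\Omega\cdot x)^2$. The part of $p$ which is odd in $x_1$ is therefore $\varpi(r)x_1x_3$, where $(r\varpi')'+5\varpi'=-\chi_0'$. Integration over $(0,\infty)$ gives $\varpi(0)=-\frac15$. Hence $f'(0)=-\frac35$.

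Take $t_0=0$ and $T=Q_0^{-1}$. Let $\xi(T)$ be the unit vector along the component of $g(T)$ orthogonal to $Z(T)$. Then $f(T)=0$, and on $[0,T]$ the function $f'$ is within $O(Q_0^{-1})$ of the value just computed. Solve \eqref{ab} backward from the values in (C3). Since $\lambda T$ is small, all propagators are close to the identity, and we can take $w=2$. As $caf<0$ for $t<T$, the function $cb\exp\int_0^t\delta_1$ is strictly decreasing. It is negative at $T$, and it is positive at $0$ because $T^2\gg Q_0^{-2B}$. The remaining conditions are immediate.
\end{proof}

\begin{lemma}\label{Lstep}
Let a $Q_-$-configuration be given, with solution $S$ and times $t_0<T$, and let $Q=Q_-^B$. Then there is a $Q$-configuration whose solution $S^+$ is obtained from $S$ by Proposition \ref{P}, and whose times satisfy $t_0<t_0^+<T^+<T$. Moreover,
\begin{equation}\label{big}
|\omega^+(t_0^+,0)|\ge Q,\qquad|G^+(t_0^+)|\ge Q,
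\end{equation}
\begin{equation}\label{early}
|\nabla(S^+-S)(t,0)|\le Q^{-1}\qquad\mbox{for }t<t_0.
\end{equation}
\end{lemma}

\begin{proof}
The symbols $A,G,Z,g,c$ refer to the given configuration. We denote its wave by $\bar\xi,\bar a,\bar b,\bar f,\bar v,\bar V$, and its weight and parameters by $\bar w,\bar\lambda,\bar M,\bar N$. Unbarred symbols $\xi,a,b,f,w,\lambda,N$ refer to the new wave. Changing the signs of $\bar\xi$ and $\bar b$ if necessary, we assume $\bar\xi\cdot g>0$ at $T$.

We write $P$ for any quantity $Q^{C/B}$, and $\cE$ for any error $O(Q^{C-B})$. The notation $o(1)$ refers to $Q_0\to\infty$, uniformly in everything else. By Lemma \ref{Ltime}, the functions $A,G,Z,g,\bar\xi,\bar a,\bar b,\bar f$ and their first two derivatives are bounded by $P$. So are $|\bar\xi|^{-1}$, $|Z|^{-1}$ and $|c|^{-1}$.

We use the polynomials
$$p_r(s)=\tfrac16(s+r)^2(2r-s),\qquad f_r(s)=1+sp_r(s).$$
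Note that $p_r'=\frac12(r^2-s^2)$, and that
$$f_r(r(x-1))=1-\tfrac16r^4x^2(1-x)(3-x).$$
The function $x^2(1-x)(3-x)$ is strictly log-concave on $(0,1)$. Hence there is $r_0>1$ with $\min_{[-r_0,0]}f_{r_0}=0$. For $r>r_0$, $f_r$ has exactly two zeros in $(-r,0)$, and both are simple. Fix $r_2>r_0$ with $\int_{-r_2}^0f_{r_2}<-10$. Then fix $h\in(0,1)$ so that
$$\tfrac34\le f_r(s)\le1\qquad\mbox{for }|s+r|\le h,\quad r\in[r_0,r_2].$$
An absolute constant $r_1\in(r_0,r_2)$ is fixed in Step 3. Until then $r\in[r_1,r_2]$ is a free parameter. Put
$$\tau=\frac1{rQ},\qquad\sigma=c\tau,\qquad\Gamma=\frac1{c^2\tau^4},\qquad t=T+\tau s.$$
A dot denotes $d/ds$.

\vskip .1in
\noindent\textbf{Step 1: the new solution.}
Apply Proposition \ref{P} with the parameters $\bar M,\bar\lambda$ and $J=\lceil Q^{12}\rceil$, the wave vector $\bar\xi$, the amplitude $-\Gamma\bar V$, and the weight $Q^{\frac92}\bar w$. Its hypotheses follow from (C1) and (C2), because
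$$\Gamma\le PQ^4,\qquad\bar N^{2\alpha_0}=Q_-^{\frac1{10}},\qquad\bar\lambda^{\frac12}=Q_-^{\frac18},\qquad\bar M=Q^{B^2},\qquad\bar\lambda(T-t_0)\le1.$$
We obtain a $Q^{B^3}$-layer $S^+$ over $S$ with $\|\nabla S^+\|_{L^\infty}\le Q^5$, and $\nabla S^+(\cdot,0)$ is continuous in $r$. Estimate \eqref{early} follows from \eqref{Pgrad} and (C2). Furthermore,
$$A^+=A-\Gamma\bar v\otimes\bar\xi+\cE.$$
Let $D'=AD-\Gamma\bar v$ and $D(0)=0$. Then $D\cdot\bar\xi=0$ and $|D|\le PQ^4$. A fundamental matrix for $A-\Gamma\bar v\otimes\bar\xi$ is $(I+D\otimes\bar\xi)F(t,0)$, and its inverse is $F(t,0)^{-1}(I-D\otimes\bar\xi)$. By Duhamel's formula, the error in $A^+$ changes these matrices by $\cE$. Hence $|F^+(t,0)^{\pm1}|\le Q^5$. Since $\bar\xi\cdot Z=0$, we get in both dimensions
\begin{equation}\label{newG}
Z^+=Z+\cE,\qquad g^+=g+\cE,\qquad G^+=G-\Gamma\bar a\bar\xi+\cE.
\end{equation}

\vskip .1in
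\noindent\textbf{Step 2: the new wave vector.}
On $-r_2-1\le s\le0$, conditions (C3), (C4) and \eqref{ab} give, in $C^1$ with respect to $s$,
\begin{equation}\label{old}
\bar a,\ |\bar\xi|,\ |Z|=1+o(1),\qquad\frac{\bar f}\sigma=s+o(1),\qquad\frac{\bar b}{c\tau^2}=\frac{s^2-r^2}2+o(1).
\end{equation}
So the zero of $\bar b$ in (C3) lies at $s_*=-r+o(1)$.

Let $\zeta'=-A^T\zeta$ with $\zeta(T)=-\bar\xi^\perp(T)$. Then $\zeta\times\bar\xi=Z$ at $T$. This holds at all times, as both sides solve the same equation. Thus $\zeta^\perp\cdot\bar\xi=-\bar\xi^\perp\cdot\zeta=|Z|^2$. Define $q$ on $[0,T]$ by
\begin{equation}\label{q}
q'=-\Gamma\bar b\,|Z|^2/|\bar\xi|^2,\qquad q|_{s=s_*}=0.
\end{equation}
Then $\zeta+q\bar\xi$ solves \eqref{xi} for the matrix $A-\Gamma\bar v\otimes\bar\xi$. Let $\xi$ solve \eqref{xi} for $A^+$, with the same value at $t=0$. Then $\xi\cdot Z^+=0$, and on $[0,T]$,
\begin{equation}\label{newxi}
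\aligned
&\xi=\zeta+q\bar\xi+\cE,\qquad f=\zeta^\perp\cdot g+q\bar f+\cE,\\
&\xi^\perp\cdot G^+=-\Gamma\bar a|Z|^2+O\big(P(1+|q|)\big).
\endaligned
\end{equation}
With $k=-\tau^2\xi^\perp\cdot G^+/|\xi|^2$ and $\hat b=b/\tau$, the new system \eqref{ab} reads
\begin{equation}\label{scaled}
\dot a=k\hat b-\tau\delta_2a,\qquad\dot{\hat b}=fa-\tau\delta_1\hat b,\qquad\tau\lambda=o(1).
\end{equation}

Let $s_0=-r-h$. On $[s_0,0]$, \eqref{old} and \eqref{q} give $\sigma q=p_r+o(1)$ in $C^2$. Since $q$ has a double zero at $s_*$, it follows that $\sigma q\asymp(s-s_*)^2$ there. At $T$ we have $\zeta\cdot\bar\xi=0$ and, because $\bar f(T)=0$, also $\zeta^\perp\cdot g=|Z||Z\times g|=1+o(1)$. Therefore, on $[s_0,0]$,
\begin{equation}\label{kf}
k=\frac{1+o(1)}{\sigma^2+(\sigma q)^2}\asymp\frac1{\sigma^2+(s-s_*)^4},\qquad f=f_r+o(1)\ \mbox{ in }C^1.
\end{equation}
For the $C^1$ statement, interpolate the error $\cE$ in $f$ with the bound $Q^C$ on its second derivative. That bound follows from Lemma \ref{Ltime}, applied to $S^+$.

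Thus $f$ has exactly two zeros $s_1<s_2$ in $[s_0,0]$, and $\dot f(s_2)\asymp1$. We set
$$t_0^+=T+\tau s_0,\qquad T^+=T+\tau s_2.$$
These times are ordered as required and satisfy (C1). By \eqref{newG}, the quantity in (C4) changes by at most $P\tau+\cE\le Q^{-\frac12}$, so (C4) persists.

Let $\delta_1,\delta_2$ be the dampings of frequency $N$ for the wave vector $\xi/|\xi(T^+)|$. They are at most $N^{2\alpha_0}\le\lambda$. Let $(a,\hat b)$ solve \eqref{scaled} with $a=\hat b=1$ at $s_0$.

\vskip .1in
\noindent\textbf{Step 3: the choice of $r$.}
Let $\Theta$ be the continuous argument of $a+i\hat b$, with $\Theta(s_0)=\frac\pi4$. Both $a$ and $\hat b$ are positive on $[s_0,s_1]$. On $(s_1,s_2)$ we have $f<0<k$, so $\Theta$ can cross multiples of $\frac\pi2$ only downward. As long as $a>0$, the ratio $\varrho=\hat b/a$ satisfies
\begin{equation}\label{ric}
\dot\varrho=f-k\varrho^2+o(1)\varrho.
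\end{equation}
In particular $\varrho\le C$.

Take $r=r_2$. If $\varrho$ stayed above $-1$, we would get
$$\varrho(s_2)\le1+\int_{s_0}^{s_2}f\,ds+o(1)<-7,$$
a contradiction. So $\varrho$ reaches $-1$. After that, $\dot\varrho\le o(1)|\varrho|$ while $a>0$. Hence $\Theta(s_2)\le-\frac\pi5$.

Take $r=r_1$. On $[-r+\frac h2,s_2]$ we have $k\le C$. While $\varrho\ge0$, \eqref{ric} is therefore a linear equation with source $f$ and a bounded coefficient. We have $f\ge\frac12$ on $[-r+\frac h2,-r+h]$, and $f\ge-C(r_1-r_0)-o(1)$ everywhere. Thus
$$\varrho\ge C^{-1}-C(r_1-r_0)-o(1)\qquad\mbox{on }[-r+h,s_2],$$
with $C$ independent of $r_1$. We fix $r_1$ so close to $r_0$ that the right side is positive. Then $\Theta(s_2)>0$.

The numbers $\Theta(s_2)$ and $\dot f(s_2)$ are continuous in $r$; for the second we again interpolate with the $C^2$ bound. By the intermediate value theorem, there is $r\in(r_1,r_2)$ such that
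\begin{equation}\label{tune}
\Theta(s_2)=-\arctan\frac{\dot f(s_2)}{2\tau^2Q^{2B}},
\end{equation}
since the right side is negative and $o(1)$. Fix this $r$. Then $a>0$ on $[s_0,s_2]$, and $\hat b$ has exactly one zero there. Beyond that zero $\dot\varrho\le o(1)|\varrho|$, so $|\varrho|\le C$ on $[s_0,s_2]$.

The wave of the new configuration is
\begin{equation}\label{norm}
\frac\xi{|\xi(T^+)|},\qquad\frac a{a(s_2)},\qquad\frac{\tau\hat b}{a(s_2)|\xi(T^+)|}.
\end{equation}
It solves \eqref{xi} and \eqref{ab}. Since $|\xi(T^+)|\asymp|\sigma|^{-1}$, we have
$$c^+=\frac{\dot f(s_2)}{\tau|\xi(T^+)|}\asymp|c|.$$
By \eqref{tune}, the last entry of \eqref{norm} equals $-\frac12c^+Q^{-2B}$ at $T^+$. This proves (C3).

\vskip .1in
\noindent\textbf{Step 4: amplification.}
On $I=[s_0,-r+h]$ we have $f\ge\frac12$ and $0<k\le2\sigma^{-2}$. By \eqref{ric}, $\varrho\ge|\sigma|/4$ on $I$. Now $\dot a/a=k\varrho-o(1)$, and $k\asymp\sigma^{-2}$ for $|s-s_*|\le|\sigma|^{\frac12}$. On $[-r+h,s_2]$ the coefficients of \eqref{scaled} and $\varrho$ are bounded. Since $|\sigma|\le P/Q$, we obtain
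\begin{equation}\label{gain}
a(s_2)\ge C^{-1}\exp\big(|\sigma|^{-\frac12}/C\big)\ge\exp(Q^{\frac13}),
\end{equation}
as well as $a(s')\le Ca(s)$ for $s_0\le s'\le s\le s_2$.

On $I$ the off-diagonal coefficients of \eqref{scaled} are positive. For any dampings in $[0,\lambda]$, the entries of the propagator are therefore nonnegative and comparable, within a factor $e^{2\tau\lambda}$, to those of the undamped one. We compare with our solution, whose components lie between $|\sigma|a/4$ and $Ca$. Using also the boundedness of the coefficients on $[-r+h,s_2]$, we see that the propagator from $s'$ to $s$ is at most
$$C|\sigma|^{-1}a(s)/a(s'),\qquad s_0\le s'\le s\le s_2.$$
The normalization \eqref{norm} costs a further factor $C/|\tau\sigma|\le PQ^2$. Thus (C2) holds on $[t_0^+,T^+]$ with
$$w=\big(1+(r_2+1)^5\big)\,a/a(s_2).$$

\vskip .1in
\noindent\textbf{Step 5: the earlier times.}
We claim that
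\begin{equation}\label{cubic}
P^{-1}|s|^3\le\sigma q\le P|s|^3\qquad\mbox{for }-T/\tau\le s\le s_0.
\end{equation}
The upper bound follows from \eqref{q} and the Taylor estimate $|\bar b|\le P(T-t)^2$, valid for $T-t\ge\tau$.

For the lower bound, (C3) shows that $\sigma q$ increases as $t$ decreases from $t_0^+$ to $t_0$. Also $\sigma q\ge C^{-1}$ at $t_0^+$. Integrating the equation for $\bar b$ from $T$ gives
$$\bar b/c\ge\tfrac14(T-t)^2\qquad\mbox{for }2Q^{-1}\le T-t\le P_1^{-1},$$
where $P_1=Q^{C/B}$ is fixed and $P_1^{-1}\le T-t_0$. Hence $\sigma q\ge|s|^3/C$ for $T-t\le P_1^{-1}$, and $\sigma q\ge(P_1\tau)^{-3}/C$ on the rest of $[t_0,t_0^+]$. On $[0,t_0)$ we have $|\bar b|\le e^{-\bar\lambda}$, so $\sigma q$ varies by at most $P\tau^{-3}e^{-\bar\lambda}$, which is much smaller. Since $|s|\le\tau^{-1}$, this proves \eqref{cubic}.

By \eqref{newxi}, $\zeta^\perp\cdot\xi=q|Z|^2+\cE$, so $|\xi|\ge|q|/P$ for $s\le s_0$. Moreover $|q|\le P\Gamma$ and $|\bar f|\le P\tau|s|$. Therefore
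$$|k|\le P|s|^{-6},\qquad|f|\le P|s|^4\qquad(s\le s_0).$$
For every solution of \eqref{scaled} with dampings in $[0,\lambda]$, the quantity $|s|^5|a|+|\hat b|$ thus has logarithmic derivative at most $P|s|^{-1}+\tau\lambda$ in absolute value. We extend the weight by
$$w(t)=w(t_0^+)\exp\int_s^{s_0}\big(P|s'|^{-1}+\tau\lambda\big)\,ds'.$$
It dominates the normalized wave. It satisfies \eqref{weight} with constant $Q^{20}$, because the changes of norm cost at most $CQ^5$. The integral is at most $P\log(1/\tau)+\lambda\le2\lambda$. By \eqref{gain},
$$w\le C\exp\big(2Q^{\frac14}-Q^{\frac13}\big)\le e^{-\lambda}\qquad\mbox{on }[0,t_0^+].$$
This completes (C2).

Finally, \eqref{newG} and \eqref{old} give $|G^+(t_0^+)|\ge\Gamma/2\ge Q^3$. If $d=3$, then $G^+=Z^+\times\omega^+(t,0)$, and \eqref{big} follows. If $d=2$, then $\omega^+(t,0)=\omega(t,0)-\Gamma\bar b+\cE$, and $\Gamma|\bar b(t_0^+)|\ge Q^2/P$ by \eqref{old}. So \eqref{big} holds in this case too.
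\end{proof}

\begin{proof}[The proof of Theorems \ref{T1} and \ref{T2}]
Let $Q_j=Q_0^{B^j}$. Lemmas \ref{Lbase} and \ref{Lstep} give $Q_j$-configurations, with solutions $S_j$ and times $t_j<T_j$. The sequence $t_j$ increases strictly, $T_j$ decreases, and both converge to some $T_*\in(0,1)$. For $t\le T'<T_*$, \eqref{PH} gives
$$\|(S_{j+1}-S_j)(t)\|_{H^m}\le C_mQ_j^{2mB^4}\exp\big(-Q_j^{\frac14}(T_*-T')\big).$$
The right side is summable for each $m$. Hence $S_j$ converges in $C([0,T'];H^m)$, for all $m$ and all $T'<T_*$, to a solution $S$ of \eqref{sys}. By the weighted form of \eqref{PH}, $S(0)$ is a Schwartz function. By uniqueness of smooth solutions, $S$ is the solution with these data.

Let $N_j=Q_j^{B^3}$. By \eqref{layer} and (C1), the increment $S_j-S_{j-1}$ is bounded by $N_j^{-1+\varepsilon}$, and its gradient by $N_j^\varepsilon$. Its $C^{9/10}$ norm is thus at most $CN_j^{\varepsilon-\frac1{10}}$, which is summable.

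Finally, for $j\ge1$, \eqref{early} and continuity in time give
$$|\nabla(S-S_j)(t_j,0)|\le\sum_{i>j}Q_i^{-1}\le1.$$
By \eqref{big}, $|\omega(t_j,0)|\ge Q_j-C$. If $d=2$, also $|\nabla\theta(t_j,0)|\ge Q_j-C$. Both theorems follow.
\end{proof}

\appendix

\section{The proof of Lemmas \ref{Lop} and \ref{Ltime}}\label{app}

\begin{proof}[The proof of Lemma \ref{Lop}]
Let $\mathsf t_hf=f(\cdot+h)$. For an operator $O$ on $L^2(dy)$, put $O_h=\mathsf t_hO\mathsf t_{-h}$. Suppose that $O_h$ extends holomorphically to $|\im h|<r$, with norm at most $m$. Since $\mathsf t_hOf=O_h\mathsf t_hf$, the Leibniz rule and Cauchy's estimate give
$$\|Of\|_\rho\le Cm\|f\|_\rho\qquad\mbox{if }\ell_i\le r/C.$$
For real $h$ we have $[\mathsf t_h,O]=(O_h-O)\mathsf t_h$, and the same argument bounds this by $Cm|h|/r$. The argument also applies to operators bounded in terms of $\|\nabla_yf\|_{L^2}$. It therefore suffices to extend our operators to a strip of width $r=L^{-C}$. In each case $O_h$ is obtained by translating the coefficients.

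On such a strip $|\nabla S|\le1+\|\nabla S\|_{L^\infty(\R^d)}$. The matrix $\mathsf m=F^{-1}F^{-T}$ is bounded by $L^2$ there, and its Hermitian part is at least $\frac12L^{-2}$. With the isometry $R=\nabla_y(-\Delta_y)^{-\frac12}$, we have on velocities
$$I-\PP=F^{-T}R\,(R^*\mathsf mR)^{-1}R^*F^{-1}.$$
So $\PP_h$ is holomorphic and bounded by $L^C$. It has norm one for real $h$, and hence norm at most two on a narrower strip of width $L^{-C}$. This handles $\PP$ and $\cL_S$.

In the variable $y$, the operator $-\Delta$ is $\mathcal H=-\dv_y(\mathsf m\nabla_y)$, and
$$\Lambda^\alpha=\frac{\sin(\pi\alpha/2)}\pi\int_0^\infty s^{\frac\alpha2-1}\mathcal H(s+\mathcal H)^{-1}\,ds.$$
By the Lax-Milgram lemma, $(s+\mathcal H_h)^{-1}$ is holomorphic in $h$, with norm at most $s^{-1}$. Thus $f_1=\mathcal H_h(s+\mathcal H_h)^{-1}f$ satisfies $\|f_1\|_{L^2}\le2\|f\|_{L^2}$. Testing $sf_1+\mathcal H_hf_1=\mathcal H_hf$ against $f_1$ also gives
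$$\|f_1\|_{L^2}\le L^Cs^{-\frac12}\|\nabla_yf\|_{L^2}.$$
We assign the range $s\le K^2$ to $\cD'$ and use the first bound. We assign the range $s>K^2$ to $\cD''$ and use the second. The constants are uniform because $\sin(\pi\alpha/2)\le\pi\alpha/2$. The same applies to $\Lambda^\beta$.
\end{proof}

\begin{proof}[The proof of Lemma \ref{Ltime}]
Let $O$ be one of $I$, $\Lambda^\alpha$, $\Lambda^\beta$ and $\nabla^2\Delta^{-1}$. We claim that, if $\|f\|_{H^3}\le CL^C$, then
\begin{equation}\label{LP}
\|Of\|_{L^\infty}+\|[u\cdot\nabla,O]f\|_{L^\infty}\le\gamma^C(1+\|f\|_{L^\infty}).
\end{equation}
Let $k_j$ be the kernel of the Littlewood-Paley piece of $O$ at frequency $2^j$. Since $\dv u=0$, the corresponding commutator has kernel $(u(x)-u(x'))\cdot\nabla k_j(x-x')$. So this piece contributes at most $C\gamma2^{\alpha_0|j|}\|f\|_{L^\infty}$ to \eqref{LP}. By Bernstein's inequality, it also contributes at most $CL^C2^{-|j|/4}$. We use the first bound for $|j|\le C(1+\log L)$ and the second otherwise. This gives \eqref{LP}.

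Differentiating the equations in $x$, we find
$$D_t\nabla S=-\nabla S\,\nabla u-\cD\nabla S+\nabla\cB S-(\nabla^2p,0),\qquad\Delta p=\partial_2\theta-{\rm tr}\,(\nabla u)^2.$$
The right side is a sum of terms $Of$, with $f$ linear or quadratic in $\nabla S$. Thus $\|D_t\nabla S\|_{L^\infty}\le\gamma^C$ and $\|D_t\nabla S\|_{H^3}\le CL^C$. Since
$$D_tOf=OD_tf+[u\cdot\nabla,O]f,$$
a second use of \eqref{LP} gives $\|D_t^2\nabla S\|_{L^\infty}\le\gamma^C$. At the origin $D_t=\partial_t$, which proves the lemma.
\end{proof}

\end{document}
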